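\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{MainThm}{Theorem \ref{Thm:covering}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\title[The Covering Radius of the Lattices in a Genus]{The Siegel Eisenstein Series and the Covering Radius of the Lattices in a Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Conway--Thompson and Buser--Sarnak, unimodular and symplectic lattices give sphere packings of Minkowski--Hlawka quality. For sphere coverings by such lattices, the known upper bounds on the density are exponential in the dimension $n$. We prove a polynomial bound.

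Part 1 estimates moments of order proportional to $n$ of periodized radial functions, by means of the Siegel Eisenstein series. Part 2 deduces that in every genus of positive definite lattices of large rank $n$, all lattices outside an exponentially small part of the mass have covering density at most $n^{C}$, with $C$ absolute. At covolume one, their squared covering radius is $\frac{n}{2\pi e}+O(\log n)$. The same holds for symplectic lattices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Rog59} Rogers constructed lattice coverings of $\R^n$ by equal balls of density $n(\log n)^{O(1)}$, and in \cite{ORW22} Ordentlich, Regev and Weiss proved that a Haar random lattice has covering density $O(n^2)$ in probability. Both proofs start from a lattice that covers most of the space and fill the holes by adjoining new vectors. This step is not available when the arithmetic type of the lattice is prescribed; a unimodular lattice, for example, has no proper integral overlattice. Here we show that prescribing the arithmetic type nevertheless costs at most a power of $n$.

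To state the result, let $L\subset\R^n$ be a lattice of covolume one. Its covering radius is $\mu(L)=\max_z\operatorname{dist}(z,L)$, and its covering density is the volume of a ball of radius $\mu(L)$. The density is at least $1$, and the unit ball has volume at most $(\pi n)^{-1/2}(2\pi e/n)^{n/2}$. Hence
\begin{equation}\label{eq:lower}
\mu(L)^2\geq \frac{n}{2\pi e}+\frac{\log n}{2\pi e}.
\end{equation}
We consider random lattices of two types.
\begin{enumerate}
\item[(G)] Fix any genus of positive definite lattices of rank $n$. Choose a class in it with probability inversely proportional to the order of its automorphism group, and rescale it to covolume one.
\item[(S)] For even $n$, choose $L=g\Z^n$ according to the invariant probability measure on $Sp_n(\R)/Sp_n(\Z)$.
\end{enumerate}
Our main result is the following.

\begin{MainThm}
There are absolute constants $C$ and $n_0$ such that, for $n\geq n_0$, a random lattice $L$ of type {\rm (G)} or {\rm (S)} satisfies
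\[
\mu(L)^2\leq\frac{n}{2\pi e}+C\log n
\]
with probability at least $1-2^{-n/5}$. Such a lattice has covering density at most $n^{\pi eC}$.
\end{MainThm}

No condition is imposed on the determinant or on the local structure of the genus. By \eqref{eq:lower}, the main term and the order of the second term are best possible. In particular, the least covering radius of a unimodular lattice, odd or even, is asymptotic to $\sqrt{n/2\pi e}$. Our value of $C$ is very large, and we do not determine the best exponent; the density is always $\gg n$ by \cite{CFR59}.

For packings, the corresponding statements follow from a first moment. They are due to Conway and Thompson for unimodular lattices \cite[Chapter II, \S 9]{MH73} and to Buser and Sarnak for symplectic lattices \cite{BS94}. For coverings, the closest earlier result is that of van Woerden \cite{vW24}. Under a mild local condition on the genus, he finds in it a lattice whose covering radius is within a constant factor of the volume bound. In the symplectic case, second moments were computed in \cite{KY21,HK26}, and Holm and Kim \cite{HK26} show that the smoothing parameter is $1+O(1/n)$ for almost all lattices. By Banaszczyk's tail estimate \cite{Ban93}, such an optimal bound on the smoothing parameter gives $\mu(L)\leq(1+o(1))\sqrt{n/2\pi}$. This exceeds the truth by the factor $\sqrt e$, and corresponds to the density $e^{n/2+o(n)}$.

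Part 1 proves a moment estimate, Theorem \ref{Thm:moment}. The Siegel--Weil formula expresses the $k$-th moment of a periodized function as a degenerate Eisenstein series, which here takes the place of Rogers' mean value formula \cite{Rog55}. We need $k$ to be proportional to $n$, so the rank of the Eisenstein series grows with its weight. We attach a height to each term, count the terms of bounded height uniformly in $k$, and bound each term by a power of its height.

Part 2 contains the geometric consequences. We construct a test function to which the moment estimate applies. It shows that the proportion of space left uncovered is smaller than $n^{-n}/2$, and holes this small disappear when the radius is multiplied by $1+\frac1n$. We then apply the result to simultaneous packing and covering, and to abelian varieties.

\part{Moments and the Siegel Eisenstein Series}

\section{Definitions and Notation}

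We write $[k]=\{1,\dots,k\}$. The covolume of a lattice is taken in its real span, where its dual lattice also lies. The zero lattice has covolume $1$. The letters $C_1,C_2,\dots$ denote absolute constants.

\subsection{Random Lattices}
Each random lattice $L$ carries a rational bilinear form $(\cdot,\cdot)$.

In case (G), let $S$ be the Gram matrix of one member of the genus. Multiplying the form by a positive rational number does not change the rescaled lattices. We may therefore assume, allowing $S$ to be rational, that
\[
\lambda:=(\det S)^{1/n}=\prod_p p^{e_p},\qquad |e_p|\leq\tfrac12 .
\]
On the rescaled lattice the form is $(x,y)=\lambda\langle x,y\rangle$. We put $\epsilon=1$.

In case (S), $(\cdot,\cdot)$ is the standard symplectic form and $S$ is its matrix. We put $e_p=0$, $\lambda=1$ and $\epsilon=i$.

For a Schwartz function $\phi$ on $\R^n$ we write $\phi_L(z)=\sum_{x\in L}\phi(z+x)$.

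\subsection{Rational Subspaces and Forms}
Let $A\subset\Q^k$ be a subspace of dimension $d$. We put $A_\Z=A\cap\Z^k$ and let $\ell_1,\dots,\ell_k$ be the coordinate functions on $A$. By a \emph{form} on $A$ we mean a rational bilinear form $\beta$, symmetric in case (G) and alternating in case (S). In both cases $\epsilon\beta$ is Hermitian. Unless another basis is specified, determinants of forms are taken in a basis $a_1,\dots,a_d$ of $A_\Z$.

An element $x=(x_1,\dots,x_k)$ of $\R^n\otimes A\subset(\R^n)^k$ can be written uniquely as $\sum_u z_u\otimes a_u$. We put
\[
dx=dz_1\cdots dz_d,\qquad \beta[x]=\sum_{u,v}\beta(a_u,a_v)(z_u,z_v).
\]
For a rational matrix $M$, let $\|\wedge^rM\|_p$ be the largest $p$-adic absolute value of an $r\times r$ minor, with $\|\wedge^0M\|_p=1$. Define
\[
\nu(\beta)=\prod_p\max_{r\geq0}\,p^{-re_p}\|\wedge^r\beta\|_p\ \geq 1 .
\]
If the non-zero elementary divisors of $\beta$ have $p$-adic absolute values $p^{v_{p,u}}$, then
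\begin{equation}\label{eq:nu}
\nu(\beta)=\prod_{p,u}p^{\max(v_{p,u}-e_p,\,0)} .
\end{equation}
A minor of $\beta-\beta'$ is a signed sum of products of minors of $\beta$ and $\beta'$ of complementary sizes. Hence $\nu(\beta-\beta')\leq\nu(\beta)\nu(\beta')$.

\subsection{Gaussians}
We use three normalizations of the Gaussian on $\R^n$:
\[
e_\tau(x)=e^{\pi i\tau|x|^2},\qquad g_\tau=(\Ima\tau)^{n/2}e_\tau,\qquad \gamma_\tau=(-i\tau)^{n/2}e_\tau .
\]
For $\Ima\tau>0$ one has $\int|g_\tau|=1$ and $\int\gamma_\tau=1$. If $\sum_j(\Ima\tau_j)\ell_j^2$ is positive definite on $A$, then
\begin{equation}\label{eq:gauss}
\Big|\int_{\R^n\otimes A}\prod_{j=1}^k e_{\tau_j}(x_j)\,e^{\pi i\beta[x]}\,dx\Big|
=\Big|\det\Big(\sum_j\tau_j\ell_j^2+\epsilon\lambda\beta\Big)\Big|^{-n/2}.
\end{equation}
Indeed, the integral is a product of $n$ Gaussian integrals over $\R^d$ in case (G), and of $n/2$ Gaussian integrals over $\C^d$ in case (S).

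\section{Background on the Siegel--Weil Formula and on Sublattices}

\subsection{The Siegel--Weil Formula}

\begin{Thm}[Siegel \cite{Sie35}, Weil {\cite[Th\'eor\`emes 1 and 5]{Wei65}}]\label{Thm:SW}
Let $n>2m+2$ and let $F$ be an $O(n)$-invariant Schwartz function on $(\R^n)^m$. Then
\[
\E\sum_{x\in L^m}F(x)=\sum_{A\subset\Q^m}\ \sum_\beta c(A,\beta)\int_{\R^n\otimes A}F(x)\,e^{\pi i\beta[x]}\,dx .
\]
Here $A$ runs over all subspaces, $\beta$ runs over all forms on $A$, and $c(A,\beta)$ is the mean value of the periodic function $e^{-\pi i\beta[x]}$ on $L\otimes A_\Z$. The series converges absolutely.
\end{Thm}

This is Weil's identity for the product of $F$ with the characteristic function of $(L\otimes\widehat\Z)^m$. The right side is the Siegel Eisenstein series on $Sp_{2m}$ or its double cover in case (G), and on $O(m,m)$ in case (S). Its terms are indexed by the rational maximal isotropic subspaces of $\Q^{2m}$, that is, by the pairs $(A,\beta)$. The Gauss sum $c(A,\beta)$ is the contribution of the finite places.

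\begin{Lem}\label{Lem:gausssum}
One has $|c(A,\beta)|\leq\nu(\beta)^{-n/2}$.
\end{Lem}

\begin{proof}
The quadratic form $\beta[x]$ on $\Z^{nd}$ has the symmetric matrix $M=S\otimes\beta$. Expand $|c(A,\beta)|^2$ as a mean over pairs $(x,x+y)$ and average over $x$ first. This bounds it by the density of the $y\in\Z^{nd}$ with $My\in\Z^{nd}$. That density is $\prod_p(\max_r\|\wedge^rM\|_p)^{-1}$. Finally,
\[
\|\wedge^{nr}M\|_p\geq|\det S|_p^r\,\|\wedge^r\beta\|_p^n=\big(p^{-re_p}\|\wedge^r\beta\|_p\big)^n. \qedhere
\]
\end{proof}

\begin{Cor}\label{Cor:unfold}
Let $\phi$ be a real radial Schwartz function and let $2\le k<n/2$. Then
\[
\E\int_{\R^n/L}\phi_L^k\ \leq\sum_{A\subset\Q^k}\ \sum_\beta\nu(\beta)^{-n/2}\,|\mathcal I(A,\beta)|,
\qquad
\mathcal I(A,\beta)=\int_{\R^n\otimes A}\prod_{j=1}^k\phi(x_j)\,e^{\pi i\beta[x]}\,dx .
\]
\end{Cor}

\begin{proof}
By unfolding, $\int_{\R^n/L}\phi_L^k$ is the sum over $L^{k-1}$ of
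\[
F(x_2,\dots,x_k)=\int_{\R^n}\phi(z)\prod_{j\geq2}\phi(z+x_j)\,dz .
\]
Apply Theorem \ref{Thm:SW} to $F$. For $A'\subset\Q^{k-1}$ put $A=\Q(1,\dots,1)\oplus(0\times A')$, and extend forms on $A'$ by zero on the first summand. Since $A_\Z=\Z(1,\dots,1)\oplus(0\times A'_\Z)$, the integral attached to $(A',\beta)$ is $\mathcal I(A,\beta)$. Now use Lemma \ref{Lem:gausssum} and enlarge the sum.
\end{proof}

\subsection{Sublattices of $\Z^N$}
Every sublattice of $\Z^N$ has covolume at least $1$. If $\Lambda$ is any lattice and $M$ is a primitive sublattice of $\Lambda^*$, then
\begin{equation}\label{eq:dual}
\covol(\Lambda\cap M^\perp)=\covol(\Lambda)\covol(M).
\end{equation}
We use two special cases of this standard identity. First, $\covol(\Z^N\cap\Gamma^\perp)\leq\covol(\Gamma)$ for every sublattice $\Gamma\subset\Z^N$. Second, intersecting $\Lambda$ with the kernel of a non-zero $\ell\in\Lambda^*$ multiplies the covolume by at most $\|\ell\|$.

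\begin{Lem}\label{Lem:sublattices}
For $\Delta\geq1$, the lattice $\Z^N$ has at most $2^N\Delta^{2N+2}$ sublattices, of all ranks together, of covolume at most $\Delta$.
\end{Lem}

\begin{proof}
For such a sublattice $\Gamma$, the lattice $\Gamma'=\Gamma\oplus(\Z^N\cap\Gamma^\perp)$ has index at most $\Delta^2$ in $\Z^N$. There are at most $m^N$ sublattices of index $m$, as one sees by descending in steps of prime index. So there are at most $\Delta^{2N+2}$ choices of $\Gamma'$. By the theorem of Eichler and Kneser \cite{Kne54}, $\Gamma'$ is in a unique way an orthogonal sum of indecomposable sublattices. There are at most $N$ of these, and $\Gamma$ is the sum of some of them.
\end{proof}

\section{The Terms of the Eisenstein Series}

We first describe the plan. To estimate $\mathcal I(A,\beta)$ we write each factor $\phi(x_j)$ as a superposition of Gaussians, in a way that depends on $A$.
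\begin{itemize}
\item A set $K$ of coordinates determines the others. Outside $K$ we use the bounded functions $e_t$ with $t$ real.
\item On $K$ we use the integrable functions $g_\tau$.
\item On a subset $I\subset K$ the coordinates satisfy very few relations. There we may also use $\gamma_\tau$, although its $L^1$-norm can be exponentially large. This is how cancellation in $\phi$ enters the estimate.
\end{itemize}

\subsection{The Sets $K$ and $I$}
Let $A\subset\Q^k$ have dimension $d$. For each $K'\subset[k]$ such that the projection $A\to\Q^{K'}$ is injective, let $D_{K'}$ be the squared covolume of the image of $A_\Z$. Fix a set $K=K(A)$ that maximizes $9^{-|K'|}D_{K'}$, and put $D=D(A)=D_K$.

From now on $A$ has the Euclidean structure $\sum_{j\in K}\ell_j^2$. We write $\Lambda$ for $A_\Z$ with this structure. It is isometric to a sublattice of $\Z^K$, and $[\Lambda^*:\Lambda]=D$. Comparing $K$ with a set of size $d$, and using $D_{K\cup\{j\}}=D(1+\|\ell_j\|^2)$ for $j\notin K$, we obtain
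\begin{equation}\label{eq:K}
9^{|K|-d}\leq D,\qquad \|\ell_j\|^2\leq8\ \ (j\notin K),\qquad \|\ell_j\|\leq1\ \ (j\in K).
\end{equation}
For $J\subset[k]$, let $A_J$ be the space of vectors of $A$ that are supported in $J$.

\begin{Lem}\label{Lem:I}
There is a set $I=I(A)\subset K$ with $k-|I|\leq19(k-d)$ such that every $J\subset I$ satisfies
\[
|J|-\dim A_J\leq\log_2D,\qquad \covol(\Lambda\cap A_J)\leq D^2 .
\]
\end{Lem}

\begin{proof}
Let $\rho_1,\dots,\rho_k$ be the coordinate functions on the orthogonal complement $A^\perp$ of $A$ in $\Q^k$. Thus $a\in A$ if and only if $\sum a_j\rho_j=0$. Choose disjoint sets $B_1,\dots,B_{18}$ in turn, each a maximal set of unused indices whose $\rho_j$ are linearly independent. Let $I_0$ be the set of remaining indices, let $U$ be the span of their $\rho_j$, and put $w=\dim U$. We take $I=I_0\cap K$. Then $k-|I|\leq19(k-d)$, and $|J|-\dim A_J\leq w$ for all $J\subset I$.

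We claim that $2^w\leq D$. Choose $B'\subset B_1$ whose $\rho_j$ form a basis of a complement of $U$ in the dual of $A^\perp$, and put $K'=[k]\setminus B'$. The projection $A\to\Q^{K'}$ is injective, and $|K'|=d+w$. The lattice $R=A^\perp\cap\Z^{K'}$ has rank $w$, and $\covol(R)^2\leq D_{K'}$ by \eqref{eq:dual}.

The elements of $U$ separate the points of $R$, and $U$ lies in the span of $\{\rho_j:j\in B_l\}$ for each $l$. Hence each of the $18$ integral forms $\sum_{j\in B_l}\rho_j^2$ is positive definite on $R$. Minkowski's determinant inequality gives $\covol(R)^2\geq18^w$. By the choice of $K$,
\[
D\geq9^{d-|K|}D\geq9^{-w}D_{K'}\geq2^w .
\]

To bound the covolume, cut $\Lambda$ first by the equations $\ell_j=0$ for $j\in K\setminus J$. By \eqref{eq:K} this does not increase the covolume, and the resulting lattice has rank at most $|J|$. Then impose $\ell_j=0$ for $j\notin K$, one at a time. At most $w$ of these equations lower the rank. Therefore $\covol(\Lambda\cap A_J)\leq D^{1/2}8^{w/2}\leq D^2$.
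\end{proof}

\subsection{Heights}
For $t\in\R^k$, let $X$ be the Hermitian operator on the Euclidean space $A\otimes\C$ attached to $\sum_jt_j\ell_j^2+\epsilon\lambda\beta$. We define
\[
H_t(A,\beta)=D\,\nu(\beta)\det(1+X^2)^{1/2}.
\]
All three factors are at least $1$. We also regard $\beta$ as an operator on $A$. Its rationality is used through the next lemma.

\begin{Lem}\label{Lem:product}
Let $A_1\subset A$ be a rational subspace, and let $s_1,\dots,s_r$ be the non-zero singular values of $\beta:A_1\to A$. Then
\[
\prod_{u=1}^r\lambda s_u\ \geq\ \frac{1}{D^{1/2}\covol(\Lambda\cap A_1)}\ \prod_p\frac{p^{re_p}}{\|\wedge^r\beta\|_p}.
\]
The product over $p$ is at least $\nu(\beta)^{-1}$.
\end{Lem}

\begin{proof}
Let $M_1$ be the quotient of $\Lambda\cap A_1$ by its intersection with $\ker\beta$, with the quotient metric, and let $M_2=\Lambda^*\cap\beta(A_1)$. Sublattices of $\Lambda$ have covolume at least $1$. Hence $\covol(M_1)\leq\covol(\Lambda\cap A_1)$ and, by \eqref{eq:dual}, $\covol(M_2)\geq D^{-1/2}$.

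Let $q\in\Q^\times$ be the determinant of $\beta:M_1\otimes\Q\to M_2\otimes\Q$ in integral bases. Then $\prod s_u=|q|\covol(M_2)/\covol(M_1)$. Moreover, $q$ is a minor of $\beta$ in suitable bases of $\Lambda$ and $\Lambda^*$, so $|q|_p\leq\|\wedge^r\beta\|_p$. The product formula gives the inequality. The last assertion follows from the definition of $\nu$.
\end{proof}

\begin{Prop}\label{Prop:count}
For every $k\geq1$ and every $t\in\R^k$,
\[
\sum_{A\subset\Q^k}\ \sum_\beta H_t(A,\beta)^{-200k}\leq(C_1k)^{32k}.
\]
\end{Prop}

\begin{proof}
By a dyadic decomposition, it suffices to show that at most $(C_2k)^{32k}T^{195k}$ pairs have $H_t(A,\beta)\leq T$, for every $T\geq1$.

\emph{Step 1: the subspaces.} The space $A$ is determined by $K$, the lattice $\Lambda\subset\Z^K$ and the vectors $\ell_j\in\Lambda^*$ for $j\notin K$. There are at most $2^k$ choices of $K$. As $D\leq T$, Lemma \ref{Lem:sublattices} leaves at most $2^kT^{k+1}$ choices of $\Lambda$. By \eqref{eq:K}, two possible values of $\ell_j$ in the same class of $\Lambda^*/\Lambda$ differ by an integer vector of squared length at most $32$. So each $\ell_j$ has at most $T(2k+1)^{32}$ possible values. In total there are at most $4^k(2k+1)^{32k}T^{3k}$ subspaces.

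\emph{Step 2: the graph of a form.} Fix $A$. The form $\beta$ is determined by the lattice
\[
\Gamma_\beta=\{(a,\beta a):a\in\Lambda,\ \beta a\in\Lambda\}\subset\Z^{2k}.
\]
We claim that $\covol(\Gamma_\beta)\leq H^4$, where $H=H_0(A,\beta)$.

Let $\nu=\nu(\beta)$, let $r$ be the rank of $\beta$, and let $s_1,\dots,s_r$ be its non-zero singular values. In the notation of \eqref{eq:nu}, Lemma \ref{Lem:product} with $A_1=A$ gives
\[
\prod_{p,u}p^{e_p-v_{p,u}}\leq D\prod_u\lambda s_u\leq H/\nu,
\qquad\text{hence}\qquad
\prod_{p,u}p^{|v_{p,u}-e_p|}\leq\nu H .
\]
Since $v_{p,u}\in\Z$ and $|e_p|\leq\frac12$, we have $|e_p|\leq|v_{p,u}-e_p|$. Thus $\max(1,\lambda^{-1})^r\leq\nu H$, and
\[
\prod_u(1+s_u^2)^{1/2}\leq\nu H\prod_u(1+\lambda^2s_u^2)^{1/2}=H^2/D .
\]
For the same reason $\max(v_{p,u},0)\leq2\max(v_{p,u}-e_p,0)$. So the $a\in\Lambda$ with $\beta a\in\Lambda^*$ form a subgroup of index at most $\nu^2$, and those with $\beta a\in\Lambda$ form one of index at most $\nu^2D$. It follows that
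\[
\covol(\Gamma_\beta)\leq\nu^2D\cdot D^{1/2}\cdot H^2/D\leq H^4 .
\]

\emph{Step 3: the forms.} Write $s_u(\cdot)$ for singular values in decreasing order. Weyl's inequality gives
\[
s_{2u}(X-X')\leq s_{2u-1}(X-X')\leq s_u(X)+s_u(X').
\]
Also $1+(s+s')^2\leq(1+s^2)^2(1+s'^2)^2$. Together with the submultiplicativity of $\nu$, this yields
\[
H_0(A,\beta-\beta')\leq H_t(A,\beta)^4H_t(A,\beta')^4 .
\]
Fix one $\beta'$ with $H_t(A,\beta')\leq T$. By Step 2, every $\beta$ with $H_t(A,\beta)\leq T$ has $\covol(\Gamma_{\beta-\beta'})\leq T^{32}$. By Lemma \ref{Lem:sublattices} there are at most $4^kT^{32(4k+2)}\leq4^kT^{192k}$ such forms.
\end{proof}

\subsection{A Lower Bound for the Automorphy Factor}
Put $\delta=1/2000$.

\begin{Prop}\label{Prop:det}
Let $J\subset I(A)$, and let $\tau\in\C^k$ satisfy
\[
\tau_j\in\R\ \ (j\notin K),\qquad 0<\Ima\tau_j\leq3\ \ (j\in K),\qquad |\Rea\tau_j|\leq\delta\Ima\tau_j\ \ (j\in J).
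\]
Define $t=t(\tau,J)$ by $t_j=0$ for $j\in J$ and $t_j=\Rea\tau_j$ for $j\notin J$. Then
\[
\nu(\beta)\Big|\det\Big(\sum_j\tau_j\ell_j^2+\epsilon\lambda\beta\Big)\Big|
\ \geq\ H_t(A,\beta)^{1/10}\prod_{j\in J}|\tau_j|\prod_{j\in K\setminus J}\Ima\tau_j .
\]
\end{Prop}

\begin{proof}
Write $H=H_t(A,\beta)$, $\nu=\nu(\beta)$, $y_j=\Ima\tau_j$ and $Y=\sum_{j\in K}y_j\ell_j^2$. Let $X$ be the operator in the definition of $H$.

\emph{Step 1: a large kernel.} On $A_J$ the operator $X$ agrees with $\epsilon\lambda\beta$. Let $r$ be the rank of $\beta:A_J\to A$, and let $s_1,\dots,s_r$ be its non-zero singular values. Restriction to a subspace does not increase singular values. Hence, by Lemmas \ref{Lem:I} and \ref{Lem:product},
\[
H^2\geq D^2\nu^2\prod_u(1+\lambda^2s_u^2)\geq D^2\nu^2\,2^r\prod_u\lambda s_u\geq2^rD^{-1/2}.
\]
Put $N=A_J\cap\ker\beta$ and $w=|J|-\dim N$. Then $X$ vanishes on $N$, and Lemma \ref{Lem:I} gives
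\begin{equation}\label{eq:w}
2^w\leq2^rD\leq H^4 .
\end{equation}

\emph{Step 2: a factorization.} Give $A\otimes\C$ the inner product $Y$, and let $X_Y$ be the Hermitian operator that now represents $\sum t_j\ell_j^2+\epsilon\lambda\beta$. The map
\[
P:A\otimes\C\to\C^J,\qquad Pa=\big(\sqrt{y_j}\,\ell_j(a)\big)_{j\in J},
\]
is a contraction, and $P^*Pa=a$ for $a\in A_J$. Put
\[
\eta=\operatorname{diag}(\Rea\tau_j/y_j)_{j\in J},\qquad Q=P(i+X_Y)^{-1}P^* .
\]
Then $\|\eta\|\leq\delta$ and $\|Q\|\leq1$, and $Q=-i$ on $PN$. So $Q+i$ has rank at most $w$ and norm at most $2$. The determinant in the statement equals
\begin{align*}
\det Y\cdot\det(i+X_Y+P^*\eta P)
&=\det Y\cdot\det(i+X_Y)\cdot\det(1+\eta Q)\\
&=\det Y\cdot\det(i+X_Y)\cdot\det(1-i\eta)\cdot\det\big(1+(1-i\eta)^{-1}\eta(Q+i)\big).
\end{align*}

\emph{Step 3: the four factors.} The Cauchy--Binet formula, the bound $y_j\leq3$ and \eqref{eq:K} give
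\[
\det Y\geq3^{d-|K|}D\prod_{j\in K}y_j\geq D^{1/2}\prod_{j\in K}y_j .
\]
Since $Y\leq3\sum_{j\in K}\ell_j^2$, we have $s_u(X_Y)\geq s_u(X)/3$. Using $1+s^2/9\geq(1+s^2)^{1/9}$, we get
\[
|\det(i+X_Y)|\geq\det(1+X^2)^{1/18}.
\]
The third factor has absolute value $\prod_{j\in J}|\tau_j|/y_j$. The fourth is the determinant of a perturbation of the identity of rank at most $w$ and norm at most $2\delta$. By \eqref{eq:w}, its absolute value is at least $(1-2\delta)^w\geq H^{-1/90}$. Finally, $\nu D^{1/2}\det(1+X^2)^{1/18}\geq H^{1/9}$ and $\frac19-\frac1{90}=\frac1{10}$.
\end{proof}

\section{The Moment Estimate}

Consider the strip and the trapezoid
\[
\Sigma=\{\tau:\tfrac14\leq\Ima\tau\leq3\},\qquad \Omega=\{\tau\in\Sigma:|\Rea\tau|\leq\delta\Ima\tau\}.
\]
We write $\|\sigma\|$ for the total variation of a complex measure.

\begin{Def}
Let $a,b>0$. A real radial Schwartz function $\phi$ on $\R^n$ is \emph{$(a,b)$-admissible} if it has all three of the following representations:
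\begin{align}
\phi&=\int_\Omega\gamma_\tau\,d\sigma_1(\tau)+\int_\Sigma g_\tau\,d\sigma_2(\tau), & \|\sigma_1\|,\|\sigma_2\|&\leq n^{-a},\label{eq:A1}\\
\phi&=\int_\Sigma g_\tau\,d\sigma_3(\tau), & \|\sigma_3\|&\leq n^{b},\label{eq:A2}\\
\phi&=\int_\R e_t\,d\sigma_4(t), & \|\sigma_4\|&\leq n^{-19(a+b)}.\label{eq:A3}
\end{align}
\end{Def}

\begin{Thm}\label{Thm:moment}
Let $\phi$ be $(a,b)$-admissible, let $n$ be sufficiently large in terms of $a$ and $b$, and let $k\leq n/10^4$ be a positive even integer. Then
\[
\E\int_{\R^n/L}\phi_L(z)^k\,dz\leq(C_3k)^{32k}\,n^{-ak}.
\]
\end{Thm}

\begin{proof}
We start from Corollary \ref{Cor:unfold}. Fix $(A,\beta)$, and let $K=K(A)$ and $I=I(A)$. In $\mathcal I(A,\beta)$, expand $\phi(x_j)$ by \eqref{eq:A1} for $j\in I$, by \eqref{eq:A2} for $j\in K\setminus I$, and by \eqref{eq:A3} for $j\notin K$. Multiply out, and let $J\subset I$ be the set of indices at which $\sigma_1$ is chosen. The factors with $j\in K$ make the integrals absolutely convergent, so Fubini's theorem applies. By \eqref{eq:gauss} and Proposition \ref{Prop:det},
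\[
\nu(\beta)^{-n/2}|\mathcal I(A,\beta)|\leq\sum_{J\subset I}\int H_{t(\tau,J)}(A,\beta)^{-n/20}\,d\sigma_{K,I,J}(\tau).
\]
Here $\sigma_{K,I,J}$ is the product of the variations of the chosen measures. It depends only on $K$, $I$ and $J$.

By Lemma \ref{Lem:I} and \eqref{eq:K}, for large $n$ its mass satisfies
\[
\|\sigma_{K,I,J}\|\leq n^{-ak+(a+b)(k-|I|)-19(a+b)(k-|K|)}\leq n^{-ak+19(a+b)(|K|-d)}\leq n^{-ak}D^{n/40}.
\]
Let $\mathbb P_{K,I,J}$ be a probability measure of which $\sigma_{K,I,J}$ is a multiple. Since $D\leq H_t(A,\beta)$ for all $t$,
\[
\nu(\beta)^{-n/2}|\mathcal I(A,\beta)|\leq n^{-ak}\sum_{J\subset I}\int H_{t(\tau,J)}(A,\beta)^{-n/40}\,d\mathbb P_{K,I,J}(\tau).
\]
There are $4^k$ triples $J\subset I\subset K\subset[k]$. For each of them, sum over $(A,\beta)$ under the integral sign. As $n/40\geq200k$, Proposition \ref{Prop:count} completes the proof.
\end{proof}

We also record the first moment.

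\begin{Lem}\label{Lem:first}
Uniformly over all random lattices of types {\rm (G)} and {\rm (S)}, for large $n$,
\[
\E\sum_{\xi\in L^*\setminus0}e^{-2\pi|\xi|^2}=O(2^{-n/4}),\qquad \E\sum_{x\in L\setminus0}\gamma_{ie}(x)=1+O(2^{-n/36}).
\]
\end{Lem}

\begin{proof}
Theorem \ref{Thm:SW} with $m=1$ gives
\[
\E\sum_{x\in L\setminus0}\gamma_{iy}(x)=1+\sum_{\beta\in\Q^\times}c(\Q,\beta)\,(1-i\lambda\beta/y)^{-n/2}.
\]
Put $H(\beta)=H_0(\Q,\beta)=\nu(\beta)(1+\lambda^2\beta^2)^{1/2}$. The term of index $\beta$ is bounded by $H(\beta)^{-n/2}$ if $y\leq1$, and by $H(\beta)^{-n/18}$ if $y\leq3$. The product formula gives $\nu(\beta)\lambda|\beta|\geq1$, so $H(\beta)\geq\sqrt2$. By Proposition \ref{Prop:count}, $\sum_{\beta\neq0}H(\beta)^{-s}=O(2^{-s/2})$ for $s\geq200$.

Taking $y=e$ gives the second claim. Taking $y=\frac12$ gives the first, because $\sum_{\xi\in L^*}e^{-2\pi|\xi|^2}=\sum_{x\in L}\gamma_{i/2}(x)$ by Poisson summation and $\gamma_{i/2}(0)=2^{-n/2}$.
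\end{proof}

\part{Applications}

\section{An Admissible Test Function}

Put $u_*=\frac{n}{2\pi e}$, so that $\gamma_{ie}(x)=e^{\pi e(u_*-|x|^2)}$. Let $\mathcal S$ be the segment $\{iy:\frac13\leq y\leq\frac12\}$. For $\tau\in\mathcal S$, the periodization of $\gamma_\tau$ is almost constant for most $L$, by Lemma \ref{Lem:first}. We make a compactly supported function admissible by subtracting a superposition of these Gaussians.

\begin{Prop}\label{Prop:test}
For every $a\geq1$ there are $b,B>0$ with the following property. For all large $n$ there exist a smooth radial probability density $f$ on $\R^n$ and a real measure $\omega$ on $\mathcal S$ such that:
\begin{enumerate}
\item $f$ is supported in the ball $|x|^2\leq u_*+B\log n$;
\item $\|\omega\|\leq n^b$;
\item with $h=\int_{\mathcal S}\gamma_\tau\,d\omega(\tau)$, the function $\phi=f-h$ is $(a,b)$-admissible.
\end{enumerate}
\end{Prop}

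\begin{proof}
Fix a probability density $\chi\in C_c^\infty(0,1)$, and write $\widehat\chi(t)=\int\chi(u)e^{-\pi itu}du$. Then $\widehat\chi$ is integrable, $|\widehat\chi|\leq1$, and $q=\sup_{|t|\geq\delta}|\widehat\chi(t)|<1$. We choose below an integer $m\geq1$ and a number $s>0$, both $O_a(\log n)$. Define
\[
f(x)=\kappa^{-1}\gamma_{ie}(x)\,\chi^{*m}\big(|x|^2-u_*-s\big),
\]
where $\kappa$ is such that $\int f=1$. This function is supported in $|x|^2\leq u_*+s+m$, which gives (1).

Under the density $\gamma_{ie}$, the variable $|x|^2$ has a Gamma distribution with mean $u_*$ and variance $n/(2\pi^2e^2)$. By Stirling's formula its density is $\gg n^{-1/2}$ on $[u_*,u_*+\sqrt n]$. Hence $\kappa\geq1/n$ for large $n$. Fourier inversion gives
\[
f=\int_{\Ima\tau=e}g_\tau\,d\sigma(\tau),\qquad d|\sigma|(t+ie)=(2\kappa)^{-1}|\widehat\chi(t)|^m\,dt .
\]
For large $n$ we have $\|\sigma\|\leq n^2$, and the part $\sigma_2$ of $\sigma$ on $|t|>\delta$ has $\|\sigma_2\|\leq n^2q^{m-1}$. Choose $m=O_a(\log n)$ so that $\|\sigma_2\|\leq n^{-a}$.

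On the remaining segment $\mathcal T=\{t+ie:|t|\leq\delta\}$, the function $g_\tau$ is $\gamma_\tau$ times a constant of modulus at most $1$. Thus
\[
f=\int_{\mathcal T}\gamma_\tau\,d\sigma'(\tau)+\int g_\tau\,d\sigma_2(\tau),\qquad\|\sigma'\|\leq n^2 .
\]

Both $\mathcal S$ and $\mathcal T$ lie in the interior of $\Omega$. By the two-constants theorem \cite[\S4.3]{Ran95} there is an absolute $\alpha\in(0,1)$ such that
\[
\|F\|_{\mathcal T}\leq\|F\|_{\mathcal S}^{\alpha}\,\|F\|_\Omega^{1-\alpha}
\]
for every $F$ that is continuous on $\Omega$ and holomorphic in its interior; the norms are supremum norms. Consequently $\|F\|_{\mathcal T}\leq\eta\|F\|_\Omega+\eta^{-1/\alpha}\|F\|_{\mathcal S}$ for every $\eta\in(0,1)$. Take $\eta=n^{-a-2}$ and $b=3+(a+2)/\alpha$. Then
\[
\Big|\int_{\mathcal T}F\,d\sigma'\Big|\leq n^{-a}\|F\|_\Omega+n^{b-1}\|F\|_{\mathcal S}.
\]
The Hahn--Banach and Riesz theorems, applied in $C(\Omega)\oplus C(\mathcal S)$, give measures with
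\[
\int_{\mathcal T}F\,d\sigma'=\int_\Omega F\,d\sigma_1+\int_{\mathcal S}F\,d\omega,\qquad\|\sigma_1\|\leq n^{-a},\quad\|\omega\|\leq n^{b-1},
\]
for all such $F$. Taking $F(\tau)=\gamma_\tau(x)$ gives \eqref{eq:A1} for $\phi=f-h$. Since $\gamma_\tau=g_\tau$ on $\mathcal S$, the measure $\sigma_3=\sigma-\omega$ gives \eqref{eq:A2}.

For \eqref{eq:A3}, put $\chi_1(u)=e^{-\pi eu}\chi(u)$. Then $\widehat{\chi_1}$ is integrable, $|\widehat{\chi_1}|\leq1$, and
\[
f(x)=\kappa^{-1}e^{-\pi es}\,\chi_1^{*m}\big(|x|^2-u_*-s\big).
\]
So $f$ is a superposition of the $e_t$, $t\in\R$, of total variation at most $n^2e^{-\pi es}$. Also
\[
\gamma_{iy}=y^{n/2}\int_\R e_t\,\frac{y\,dt}{\pi(y^2+t^2)},
\]
so $h$ is such a superposition of total variation at most $n^b2^{-n/2}$. The number $b$ does not depend on $s$. We may therefore take $\pi es=(19(a+b)+3)\log n$, which gives \eqref{eq:A3} for large $n$.

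Finally, replace $\omega$ by its real part, which replaces $\phi$ by its real part. Complex conjugation acts on the three families of Gaussians by $\tau\mapsto-\bar\tau$, and this map preserves $\Omega$, $\Sigma$ and $\R$. So all three bounds remain valid.
\end{proof}

\section{The Covering Radius}

\begin{Thm}\label{Thm:covering}
There are absolute constants $C$ and $n_0$ such that, for $n\geq n_0$, a random lattice $L$ of type {\rm (G)} or {\rm (S)} satisfies
\[
\mu(L)^2\leq\frac{n}{2\pi e}+C\log n
\]
with probability at least $1-2^{-n/5}$. Such a lattice has covering density at most $n^{\pi eC}$.
\end{Thm}

\begin{proof}
Apply Proposition \ref{Prop:test} with $a=10^5$, and put $R^2=u_*+B\log n$. Choose an even $k$ with $n/(2\cdot10^4)\leq k\leq n/10^4$. For large $n$, Theorem \ref{Thm:moment} gives
\[
\E\int_{\R^n/L}\phi_L^k\leq n^{(33-a)k}\leq n^{-3n}.
\]
By Markov's inequality and Lemma \ref{Lem:first}, the two inequalities
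\begin{equation}\label{eq:good}
\int_{\R^n/L}\phi_L^k\leq n^{-2n},\qquad\sum_{\xi\in L^*\setminus0}e^{-2\pi|\xi|^2}\leq n^{-b-1}
\end{equation}
hold outside an event of probability $n^{-n}+O(n^{b+1}2^{-n/4})$. This is at most $2^{-n/5}$ for large $n$. Let $L$ satisfy \eqref{eq:good}.

By \eqref{eq:A1} we have $|\int\phi|\leq2n^{-a}$, so $|\int h-1|\leq2n^{-a}$. The Fourier transform of $\gamma_{iy}$ is $e^{-\pi|\xi|^2/y}$, which is at most $e^{-2\pi|\xi|^2}$ for $y\leq\frac12$. Poisson summation and \eqref{eq:good} therefore give, for every $z$,
\[
|h_L(z)-1|\leq2n^{-a}+n^{-1}\leq\tfrac12 .
\]
Let $U\subset\R^n/L$ be the set of points at distance greater than $R$ from $L$. On $U$ we have $f_L=0$, and hence $|\phi_L|\geq\frac12$. By \eqref{eq:good},
\[
\operatorname{vol}(U)\leq2^kn^{-2n}<\tfrac12n^{-n}.
\]

We finish with the dilation argument of \cite{Rog59}. The image in $\R^n/L$ of a closed ball of radius $R$ has volume $1-\operatorname{vol}(U)\geq\frac12$. Multiplication by $n$ on the torus multiplies volumes by at most $n^n$. Hence the image of any closed ball of radius $R/n$ has volume at least $\frac12n^{-n}$, and it cannot be contained in $U$. It follows that $\mu(L)\leq R(1+\frac1n)$, so $\mu(L)^2\leq u_*+B\log n+O(1)$.

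The covering density is at most $(\mu(L)^2/u_*)^{n/2}\leq e^{\pi e(\mu(L)^2-u_*)}$, which gives the last assertion.
\end{proof}

\section{Simultaneous Packing and Covering}

Let $\lambda_1(L)$ be the length of a shortest non-zero vector of $L$. Butler \cite{But72} proved that there are lattices whose covering radius is at most $2+o(1)$ times their packing radius $\lambda_1(L)/2$. Such lattices exist in every genus of large rank.

\begin{Cor}\label{Cor:butler}
With probability $1-O(1/n)$, a random lattice of type {\rm (G)} or {\rm (S)} satisfies
\[
\lambda_1(L)^2\geq\frac{n}{2\pi e}-\frac{\log n}{\pi e},\qquad\mu(L)^2\leq\frac{n}{2\pi e}+C\log n .
\]
In particular, every genus of sufficiently large rank $n$ contains a lattice with
\[
\mu(L)\leq\Big(1+O\Big(\frac{\log n}{n}\Big)\Big)\lambda_1(L).
\]
All constants are absolute.
\end{Cor}

\begin{proof}
If the first inequality fails, then $\gamma_{ie}(x)\geq n$ for some non-zero $x\in L$. By Lemma \ref{Lem:first}, this has probability $O(1/n)$. The second inequality is Theorem \ref{Thm:covering}.
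\end{proof}

A principally polarized complex abelian variety of dimension $g$, with the flat metric defined by its polarization, is $\R^{2g}/L$ for a symplectic lattice $L$. Its diameter is $\mu(L)$, and the normalized Siegel volume on the moduli space $\mathcal A_g$ corresponds to the measure in (S). Theorem \ref{Thm:covering} and \eqref{eq:lower} thus give the following.

\begin{Cor}
For large $g$, every principally polarized abelian variety outside a subset of $\mathcal A_g$ of relative Siegel volume at most $2^{-2g/5}$ has diameter
\[
\sqrt{\frac{g}{\pi e}}+O\Big(\frac{\log g}{\sqrt g}\Big).
\]
\end{Cor}

\end{document}
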